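# Multiplicities of $p$-adic eigenforms at arbitrary classical crystalline points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the dimension of the space of overconvergent eigenforms attached to a classical system of Hecke eigenvalues on a definite unitary group. We assume the Taylor–Wiles hypothesis and that the Galois representation is crystalline at $p$. The number of variables is arbitrary, and so is the crystalline Frobenius. The answer is the classical multiplicity times a local invariant, obtained by pushing a twisted dualizing sheaf forward along the variety of refinements. We deduce a linear algebra criterion for all eigenforms to be classical, a closed formula in three variables, and the existence of non-classical eigenforms attached to the symmetric powers of any elliptic curve without complex multiplication.

## 1. Introduction

A classical automorphic eigenform of finite slope is in particular an overconvergent $p$-adic eigenform. If $\chi$ is its system of Hecke eigenvalues, at $p$ and away from $p$, we get an inclusion of finite dimensional spaces
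$$S^{\rm cl}_\kappa(K^p)[\chi]\subset S^\dagger_\kappa(K^p)[\chi].$$

**Question.** When is this inclusion an equality, and how large is the right-hand side in general?

Equality holds in small slope, by Coleman's theorem and its generalizations. For definite unitary groups it also holds when the refinement is not too critical [BHS2]. Hellmann, Hernandez and Schraen [HHS] discovered that it can fail. In three variables they prove that the ratio of the two dimensions is $2^r$, where $r$ counts the embeddings at which the refinement equals the Hodge flag. Their examples are induced from characters.

Both [BHS2] and [HHS] require the eigenvalues of the crystalline Frobenius to be distinct. We answer the question in any number of variables and without this requirement. A system of eigenvalues then corresponds to a whole projective variety of refinements, and all of them contribute. In particular, non-classical eigenforms occur for Galois representations that are far from induced.

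**Theorem 1.1.** *Let $n\ge3$ and let $C/\mathbb Q$ be an elliptic curve without complex multiplication. For infinitely many $p$ there are a definite unitary group in $n$ variables over a real quadratic field, a tame level $K^p$, and a system of eigenvalues $\chi$ whose Galois representation is the restriction of $\operatorname{Sym}^{n-1}H^1(C_{\overline{\mathbb Q}},\mathbb Q_p)$, such that*
$$\dim S^\dagger_\kappa(K^p)[\chi]\ \ge\ (2^{n+1}-n^2-n-1)\dim S^{\rm cl}_\kappa(K^p)[\chi]>0 .$$
*For $n=3$ the ratio of the two dimensions is exactly $3$.*

We now give precise statements. Let $F$ be totally real, and let $E/F$ be a CM quadratic extension in which the set $S_p$ of places above $p$ splits. Let $U$ be the unitary group of a totally definite Hermitian form in $n$ variables, so that $G=U(F\otimes\mathbb Q_p)=\prod_{v|p}\mathrm{GL}_n(F_v)$. Let $K^p=\prod K_v$ be a tame level, hyperspecial outside a finite set $S\supset S_p$ of split places. Let $\mathbb T^S$ be the spherical Hecke algebra at the split places outside $S$.

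Let $\Pi$ be the space of continuous $L$-valued functions on $U(F)\backslash U(\mathbb A_F^\infty)/K^p$. Let $\chi=\chi^S\otimes\delta$, where $\chi^S$ is a character of $\mathbb T^S$ and $\delta$ is a character, of weight $\kappa$, of the diagonal torus $T\subset G$. Then $S^\dagger_\kappa(K^p)[\chi]$ is the $\chi$-eigenspace in $(\Pi^{\rm la})^{N_0}$ of $\mathbb T^S$ and of the Hecke operators $[t]$, $t\in T^+$. Its locally algebraic vectors form $S^{\rm cl}_\kappa(K^p)[\chi]$. Let $\rho$ be the Galois representation attached to $\chi$. We use the same Taylor–Wiles hypothesis as [HHS]:

**(TW)** $p>2$; $E/F$ is unramified and $\zeta_p\notin E$; $U$ is quasi-split at all finite places; $K_v$ is hyperspecial at inert places; $\bar\rho$ is absolutely irreducible and $\bar\rho(\mathrm{Gal}_{E(\zeta_p)})$ is adequate.

Suppose that $\rho_v$ is crystalline, and let $\Sigma_v$ be the set of embeddings $F_v\to L$. We use powers of Frobenius to identify all the spaces $D_{\rm dR}(\rho_v)_\tau$, $\tau\in\Sigma_v$, with one space $V=L^n$. It carries the linearized Frobenius $\Phi_v$ and the complete Hodge flags $H_\tau$. The character $\delta$ gives an ordering $\underline\varphi_v=(\varphi_{v,1},\dots,\varphi_{v,n})$ of the eigenvalues of $\Phi_v$, counted with multiplicity. Let $\mathcal B_v$ be the variety of $\Phi_v$-stable complete flags that induce this ordering.

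For $1\le i\le n$, and with $z$ an indeterminate, put
$$V_{v,i}=\Big\{f\in\textstyle\bigwedge^iV:\ \bigwedge^i(z-\Phi_v)\,f=\prod_{j\le i}(z-\varphi_{v,j})\,f\Big\}.$$
Let $e_{\tau,j}$ generate $\bigwedge^jH_{\tau,j}$. Define $k_\tau$ as the dimension of the space of $(f_i)\in\bigoplus_iV_{v,i}$ such that
$$\sum_i (yf_i)\wedge e_{\tau,n-i}=0\qquad\text{for all }y\in\mathfrak{gl}_n .$$
In §3.3 we attach to $(\Phi_v,\underline\varphi_v,(H_\tau))$ an integer $\mu_v\ge1$, the dimension of a fibre of an explicit coherent sheaf.

**Theorem 1.2.** *Assume (TW), that $S^{\rm cl}_\kappa(K^p)[\chi]\neq0$, and that $\rho_v$ is crystalline for all $v|p$. Then*
$$\dim S^\dagger_\kappa(K^p)[\chi]=\Big(\prod_{v|p}\mu_v\Big)\dim S^{\rm cl}_\kappa(K^p)[\chi].$$
*Moreover:*

1. *We have $\mu_v\ge1+\sum_{\tau\in\Sigma_v}k_\tau$. Every form in $S^\dagger_\kappa(K^p)[\chi]$ is classical if and only if $k_\tau=0$ for all $\tau$.*
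2. *If $\Phi_v$ is scalar, then $k_\tau=2^n-1-\frac{n(n+1)}2$ for all $\tau\in\Sigma_v$.*
3. *If $n=2$, then $\mu_v=1$. If $n=3$, then*
$$\mu_v=1+\sum_{\mathcal F\in\mathcal B_v}\big(2^{r(\mathcal F)}-1\big),\qquad r(\mathcal F)=\#\{\tau\in\Sigma_v:H_\tau=\mathcal F\}.$$

Under the hypotheses of [HHS, Theorem 1.2] the classical eigenspace is non-zero by [BHS3, Theorem 5.1.3], and $\mathcal B_v$ is a point, so we recover that theorem. For distinct eigenvalues and any $n$, the integer $\mu_v$ is the fibre dimension of the dualizing sheaf of the trianguline variety, as expected in [HHS]. For $n\geq4$ we do not have a closed formula for $\mu_v$. We do not treat semistable non-crystalline points.

The linear map defining $k_\tau$, taken on all of $\bigoplus_i\bigwedge^iV$, is essentially the one used by Breuil and Ding [BD] to produce locally algebraic constituents outside the socle when the eigenvalues are distinct. The number in (2) appears there, and goes back to earlier work of Ding.

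Theorem 1.2 follows from a description of the patching functor $\mathcal M$ of [HHS] on the deformed Verma module $\widetilde M(\lambda)$ of highest weight $\lambda=\kappa$. In §3 we construct a projective morphism $\pi:\mathsf Y\to\mathsf S$, which models the map forgetting the triangulation. We also construct a twisted dualizing sheaf $\omega^\natural$ on a component of $\mathsf Y$. The patched local ring $R$ is a power series ring over a completed local ring of $\mathsf S$.

**Theorem 1.3.** *Under the assumptions of Theorem 1.2, let $m=\dim S^{\rm cl}_\kappa(K^p)[\chi]$. Then*
$$\mathcal M(\widetilde M(\lambda))\simeq(\pi_*\omega^\natural\otimes_{\mathcal O_{\mathsf S}}R)^{\oplus m}.$$

A description by such a direct image is in line with the conjectures of [EGH, §9.6].

The proof has three steps. First, Hecke operators at the ramified places split $\mathcal M$ into functors of rank one. Second, such a functor sends the antidominant projective to a line bundle. Instead of the explicit dévissage of [HHS], we use Krull's principal ideal theorem and Grothendieck's theorem on parafactorial rings. Third, we identify this line bundle by means of a self-duality of the patched module. The idea of determining a rank one patched module from self-duality is due to Manning [Ma]. Our pairing is analogous to the one of Kim and Bellaïche on the eigencurve [Be]; a duality for patched eigenvarieties is also studied in [SW].

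Section 2 recalls facts on category $\mathcal O$. Section 3 introduces the local model and computes $\mu_v$, and Section 4 relates the model to Galois deformations. Section 5 contains the global input and the pairing. Theorems 1.2 and 1.3 are proved in Section 6, and Theorem 1.1 in Section 7.

**Notations.** The field $L$ is a sufficiently large finite extension of $\mathbb Q_p$. We put $\Sigma=\coprod_v\Sigma_v$ and $W=\mathfrak S_n^\Sigma$, with length function $\ell$ and longest element $w_0$. We write $\mathfrak g=\mathfrak{gl}_n$, $\mathfrak t$ for its diagonal subalgebra, $\mathcal B$ for the flag variety of $V$, and $\widetilde{\mathfrak g}$ for the variety of pairs of a flag and an endomorphism preserving it. The group $N_0\subset G$ consists of the integral upper unipotent matrices, and $T^+=\{t\in T:tN_0t^{-1}\subset N_0\}$.

## 2. The deformed category $\mathcal O$

Let $(A,\mathfrak m_A)$ be the local ring of $\mathfrak t^\Sigma$ at $0$, identified as in [HHS, §2] with a localization of $U(\mathfrak t^\Sigma)$. We view roots as elements of $A$. Let $\mathcal O$ be the integral BGG category of $\mathfrak g^\Sigma$, and $\widetilde{\mathcal O}$ its deformation over $A$ from [HHS, §2.3].

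Fix a dominant weight $\lambda$ and put $\widetilde M_w=\widetilde M(ww_0\cdot\lambda)$. Let $\widetilde M_w^\vee$ be its dual, $M_w$ its reduction modulo $\mathfrak m_A$, and $L_w$ the simple quotient of $M_w$. Thus $L_{w_0}=L(\lambda)$. Let $P\in\widetilde{\mathcal O}$ be the deformed projective cover of $L_1$. We use the following standard facts [Hu], [So].

- **(O1)** $[M_w:L_{w'}]=0$ unless $w'\le w$. It equals $1$ if $w'\le w$ and $\ell(w)-\ell(w')\le2$.
- **(O2)** $P$ has a filtration in which each $\widetilde M_w$ occurs once, with $\widetilde M_{w_0}$ as a submodule. There is a surjection $q_w:P\to\widetilde M_w^\vee$, and it generates $\operatorname{Hom}(P,\widetilde M_w^\vee/\mathfrak a)$ for every ideal $\mathfrak a\subset A$. Over $\operatorname{Frac}A$ the map $(q_w):P\to\bigoplus_w\widetilde M_w^\vee$ is an isomorphism.
- **(O3)** The Shapovalov map $\widetilde M_w\to\widetilde M_w^\vee$ becomes an isomorphism after inverting the roots.

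**Lemma 2.1.** *Let $\alpha$ be a root and $w'=s_\alpha w<w$. There are a map $u:\widetilde M_w^\vee\to\widetilde M_{w'}^\vee/\alpha$ and an element $a\in A\smallsetminus(\alpha)$ with $uq_w=aq_{w'}$.*

*Proof.* Apply Verma's embedding theorem over the residue field of $(\alpha)$ and clear denominators. This gives a non-zero map $\widetilde M_{w'}/\alpha\to\widetilde M_w/\alpha$. Let $u$ be induced by its dual. Then $uq_w\ne0$, and (O2) applies. ∎

## 3. Local models

### 3.1. The Steinberg variety

Let $X=\widetilde{\mathfrak g}\times_{\mathfrak g}\widetilde{\mathfrak g}$ be the scheme of triples $(\mathcal F,\mathcal H,\nu)$ with $\nu$ preserving both flags. Let $\kappa_1,\kappa_2:X\to\mathfrak t$ give the eigenvalues of $\nu$ along $\mathcal F$ and along $\mathcal H$.

The triples with flags in relative position $w$ form a vector bundle over an orbit in $\mathcal B^2$. Let $X_w$ be its closure, and let $Z_w$ be the closure of the subbundle where $\nu$ is nilpotent. Everything in this subsection also applies to $X^\Sigma$. We recall two facts.

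- **(X1)** $X$ is a reduced local complete intersection with trivial dualizing sheaf. Its components are the $X_w$. They are normal, Cohen–Macaulay and flat over $\mathfrak t$, and $\kappa_1=w\kappa_2$ on $X_w$. See [BR] and [BHS3, §§2.2–2.3].
- **(X2)** If $w\le w'$ and $\ell(w')-\ell(w)\le2$, then $Z_w$ has multiplicity one in the scheme $X_{w'}\cap\kappa_1^{-1}(0)$. This follows from [BHS3, Theorem 2.4.7], since Schubert varieties of type A are smooth in codimension two.

We call an element of $\mathfrak g$ *regular* if its centralizer has dimension $n$.

**Lemma 3.1.** *Each $X_w$ is regular in codimension $\le2$. A point $\xi$ of codimension one of $X$ that lies on more than one component is a* node*, in the following sense: it lies on exactly two components $X_w$ and $X_{s_\alpha w}$, their intersection is reduced at $\xi$, the function $\alpha\circ\kappa_1$ vanishes at $\xi$, and $\nu$ is regular at $\xi$.*

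*Proof.* Let $\xi$ have codimension $c\le2$. By flatness, the multiplicities $n_j$ of the eigenvalues of $\nu$ at $\xi$ satisfy $\sum(n_j-1)\le c$. The decomposition into generalized eigenspaces extends to an étale neighbourhood, and $\nu$-stable flags are compatible with it. So, étale locally and up to a smooth factor, $X$ is the product of the varieties $X$ for the groups $\mathrm{GL}_{n_j}$. Each $X_w$ is normal, so it corresponds to one component of this product.

For $\mathrm{GL}_2$, up to a smooth factor, $X$ is locally given by $u(\alpha+ub)=0$. Here $u=0$ means $\mathcal F=\mathcal H$, and $b$ is the off-diagonal entry of $\nu$. Both components are smooth, and the assertions about nodes follow.

The group $\mathrm{GL}_3$ occurs only if $c=2$. Its components are smooth at the points with $\mathcal F\neq\mathcal H$ and $\nu=0$ by [HHS, §7.3], hence wherever $\mathcal F\ne\mathcal H$, by scaling $\nu$. The locus where $\mathcal F=\mathcal H$ and $\nu$ has a single eigenvalue has codimension two, and $\nu$ is regular at its generic point. Over regular $\nu$, each $X_w\to\widetilde{\mathfrak g}$ is an isomorphism. ∎

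Let $\partial X_w\subset X_w$ be the locus where the relative position is not $w$. The boundary of a Schubert variety is the zero set of a section of a line bundle, so $\partial X_w$ is locally the zero set of one function. Its generic points are therefore nodes, shared with components $X_{s_\alpha w}$ where $s_\alpha w<w$.

### 3.2. A twisted dualizing sheaf

On $\mathcal B^2$ put $\mathcal V_i=\bigwedge^i\mathcal F_i\otimes\bigwedge^{n-i}\mathcal H_{n-i}$ and $\mathcal V=\bigoplus_{i=1}^n\mathcal V_i$. The wedge product is a section $\Delta_i$ of $\mathcal V_i^\vee$. Let $D$ be the divisor of $\Delta=\prod_i\Delta_i$, and define
$$\omega^\natural=\omega_{X_{w_0}}(D).$$
Define $\theta:\mathcal V\to\mathfrak g\otimes\mathcal O$ by $\operatorname{tr}(y\,\theta(f\otimes e))=(yf)\wedge e$. We regard sheaves on $X_{w_0}$ that are equivariant for the scaling of $\nu$ as graded sheaves on $\mathcal B^2$.

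**Lemma 3.2.** *The map $\theta$ induces graded inclusions of $\mathcal O_{X_{w_0}}$-modules*
$$\mathcal O_{X_{w_0}}\subset\omega^\natural\subset\operatorname{Sym}\mathcal V^\vee .$$
*They are equalities where $\theta$ is injective on fibres. The second is an equality in degrees $0$ and $1$.*

*Proof.* If the flags are opposite, $\theta|_{\mathcal V_i}$ is $\Delta_i$ times the projector onto $\mathcal F_i$ along $\mathcal H_{n-i}$. These projectors form a basis of the fibre of $X$. If only $\Delta_i$ vanishes, the $i$-th projector is replaced by a non-zero nilpotent element. So $\theta$ is injective on fibres outside codimension two. Wherever it is injective on fibres, it identifies the total space of $\mathcal V$ with $X_{w_0}$.

By (X1), $\omega_{X_{w_0}}=\mathcal Hom(\mathcal O_{X_{w_0}},\mathcal O_X)$ is the ideal in $\mathcal O_X$ of the union of the other components. It maps isomorphically onto the radical ideal $\mathcal I$ of $\partial X_{w_0}$: both sheaves are reflexive, and they agree at the nodes. Hence $\omega^\natural=\Delta^{-1}\mathcal I\supset\mathcal O_{X_{w_0}}$. Since $D$ is reduced, this is an equality where $\theta$ is injective on fibres. The second inclusion follows because $\operatorname{Sym}\mathcal V^\vee$ is locally free on $\mathcal B^2$.

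For $i<n$ the linear coordinate on $\mathcal V_i$ is $\alpha_i/\Delta_i$, where $\alpha_i$ is the $i$-th simple root evaluated on $\kappa_1$. The coordinate on $\mathcal V_n$ is an eigenvalue of $\nu$. The function $\alpha_i\prod_{j\ne i}\Delta_j$ vanishes on $\partial X_{w_0}$, so $\alpha_i/\Delta_i\in\omega^\natural$. ∎

### 3.3. Adding the Frobenius

For $v|p$ let $\mathsf Y_v$ be the scheme of tuples $(\mathcal F,\phi,(\mathcal H_\tau,\nu_\tau)_{\tau\in\Sigma_v})$ with $(\mathcal F,\phi)\in\widetilde{\mathfrak g}$ and $(\mathcal F,\mathcal H_\tau,\nu_\tau)\in X$. Let
$$\pi:\mathsf Y_v\longrightarrow\mathsf S_v=\mathfrak g\times\mathfrak t\times(\widetilde{\mathfrak g}\times\mathfrak t)^{\Sigma_v}$$
be the projective morphism that forgets $\mathcal F$ and records the eigenvalues of $\phi$ and of the $\nu_\tau$ along $\mathcal F$. Put $s_v=(\Phi_v,\underline\varphi_v,(H_\tau,0,0)_\tau)$. The reduced fibre over $s_v$ is $\mathcal B_v$. It is a product of Springer fibres, hence connected. We drop the index $v$ for products over $S_p$.

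The scheme $\mathsf Y_v$ is a fibre product over $\mathcal B$ of locally trivial fibrations. So $\mathsf Y$ and $X^\Sigma$ are locally isomorphic up to factors that are affine spaces, and §3.1 applies to $\mathsf Y$. We obtain subvarieties $\mathsf Z_w\subset\mathsf Y_w$ for $w\in W$. The variety $\mathsf Z=\mathsf Z_{w_0}$ is the smooth locus cut out by $\nu=0$. On $\mathsf Y_{w_0}$ we write $\omega^\natural$ for the tensor product over $\tau$ of the pullbacks of the sheaves of §3.2.

**Definition 3.3.** We put $\Omega_v=\pi_*\omega^\natural$ on $\mathsf S_v$, and $\mu_v=\dim_L\Omega_v\otimes k(s_v)$.

Let $\mathsf Y^\circ\subset\mathsf Y$ be the open set where, for each $v$, one of $\phi_v$ and the $\nu_\tau$ ($\tau\in\Sigma_v$) is regular.

**Lemma 3.4.** *The set $\mathsf Y^\circ$ is the preimage of an open subset of $\mathsf S$ over which $\pi$ is a closed immersion. Its complement has codimension $\ge3$, and $\mathsf Y$ is regular at the points of the complement that have codimension $3$ in $\mathsf Y$. The complement meets each $\mathsf Z_w$ in codimension $\ge2$.*

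*Proof.* The map $\widetilde{\mathfrak g}\to\mathfrak g\times\mathfrak t$ is a closed immersion over the regular elements. Non-regular elements have codimension two in a Borel subalgebra. Non-regularity of $\nu_\tau$ is an independent condition of codimension $\ge1$. By Lemma 3.1, $X$ is regular at the points of codimension one where $\nu$ is not regular. ∎

### 3.4. Generators in degree one

Fix $v$. The sheaf $\Omega=\Omega_v$ is graded by $\mathbb N^{\Sigma_v}$, and so is its fibre $\overline\Omega$ at $s_v$. Since $\kappa_1=w_0\kappa_2$ on $X_{w_0}$, we may ignore the factors $\mathfrak t^{\Sigma_v}$ of $\mathsf S_v$. We trivialize the lines $\bigwedge^j\mathcal H_{\tau,j}$ near $H_\tau$, and write $\mathfrak b_\tau$ for the Borel subalgebra of $H_\tau$.

Put $\mathcal O(\eta_i)=(\bigwedge^i\mathcal F_i)^\vee$ and $\Gamma(\eta)=H^0(\widetilde{\mathfrak g},\mathcal O(\eta))$. For dominant $\eta$,
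$$\Gamma(\eta)\text{ is generated over }\mathcal O(\mathfrak g\times\mathfrak t)\text{ by }H^0(\mathcal B,\mathcal O(\eta)).\tag{3.1}$$
Indeed, Broer [Br, §2] proves the corresponding generation statement on $T^*\mathcal B$, together with the vanishing of higher cohomology. The graded Nakayama lemma over $\mathfrak t$ gives (3.1).

**Lemma 3.5.** *The fibre of $\Gamma(\eta_i)$ at $(\Phi_v,\underline\varphi_v)$ is the quotient $V_{v,i}^\vee$ of $\bigwedge^iV^\vee$.*

*Proof.* Let $B=\mathcal O(\mathfrak g\times_{\mathfrak t/\mathfrak S_n}\mathfrak t)$, and let $B_i$ be its ring of $\mathfrak S_i\times\mathfrak S_{n-i}$-invariants. The ring $B_i$ is generated over $\mathcal O(\mathfrak g)$ by the coefficients of $\prod_{j\le i}(z-t_j)$. Let these act on $\mathcal O(\mathfrak g)\otimes\bigwedge^iV^\vee$ by the transposes of the coefficients of $\bigwedge^i(z-\phi)$. This defines a $B_i$-module, as one checks for regular semisimple $\phi$.

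Since $B$ is free over $B_i$, the base change of this module to $B$ is free of rank $n!$ over $\mathcal O(\mathfrak g)$. By (3.1) it surjects onto $\Gamma(\eta_i)$, which has generic rank $n!$. So the two are isomorphic, and the lemma follows by taking fibres. ∎

**Proposition 3.6.** *We have $\mu_v\ge1+\sum_{\tau\in\Sigma_v}k_\tau$, and $\mu_v=1$ if all these $k_\tau$ vanish. Moreover $k_\tau\le2^n-1-\frac{n(n+1)}2$, with equality if $\Phi_v$ is scalar.*

*Proof.* By Lemma 3.2 and (3.1), $\overline\Omega$ has dimension $1$ in degree $0$. By Lemmas 3.2 and 3.5, its part of degree one in $\tau$ and zero elsewhere is the cokernel of the transpose of
$$\theta:\bigoplus_iV_{v,i}\to\mathfrak b_\tau .$$
This cokernel has dimension $k_\tau$, which gives the first inequality.

Suppose all $k_\tau$ vanish. For $\mathcal F\in\mathcal B_v$ we have $\bigwedge^i\mathcal F_i\subset V_{v,i}$, so $\theta$ is injective at $(\mathcal F,H_\tau)$. By properness and Lemma 3.2, near $s_v$ the module $\Omega$ is the algebra of sections of $\bigotimes_\tau\operatorname{Sym}\mathcal V^\vee$. By (3.1) this algebra is generated in total degree one. Its part of degree one lies in the image of $\mathcal O_{\mathsf S_v}$ by Nakayama's lemma. Hence $\Omega$ is cyclic at $s_v$.

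Finally, $\theta:\bigoplus_{i=1}^n\bigwedge^iV\to\mathfrak b_\tau$ is onto, because its image contains every Cartan subalgebra of $\mathfrak b_\tau$. So its kernel has dimension $2^n-1-\frac{n(n+1)}2$. ∎

### 3.5. The case $n=3$

**Lemma 3.7.** *If $n=3$, then $\overline\Omega$ vanishes in every multidegree with an entry $\ge2$.*

*Proof.* Write $\mathcal O(a,b)=\mathcal O(a\eta_1+b\eta_2)$. Let $\mathcal P\subset D^b(\mathcal B)$ be the smallest class that is closed under extensions and direct summands and contains the objects $\mathcal O(-a,-b)[j]$ with $a,b\ge0$ and $j\ge a+b$. Define $\mathcal P^+$ in the same way, requiring also $j\ge1$. Then $\mathcal P\otimes^L\mathcal P\subset\mathcal P$ and $\mathcal P\otimes^L\mathcal P^+\subset\mathcal P^+$.

By Bott's theorem, for $(a,b)\ne0$ the sheaf $\mathcal O(-a,-b)$ has cohomology only in degrees $<a+b$. So objects of $\mathcal P$ have no hypercohomology in degrees $>0$, and objects of $\mathcal P^+$ have none in degrees $\ge0$.

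The derived fibre of $R\pi_*\omega^\natural$ at $s_v$ is
$$R\Gamma\Big(\mathcal B,\ \mathcal K\otimes^L\bigotimes\nolimits^L_\tau\mathcal Q_\tau\Big).$$
Here $\mathcal K$ is the derived fibre of $\mathcal O_{\widetilde{\mathfrak g}}$ over $(\Phi_v,\underline\varphi_v)$, and $\mathcal Q_\tau$ is the derived fibre of the sheaf $\omega^\natural$ of §3.2 over $(H_\tau,0)\in\widetilde{\mathfrak g}$. Write $\mathcal Q_\tau=\bigoplus_{j\geq 0}\mathcal Q_j$ according to the grading. It suffices to prove that $\mathcal K,\mathcal Q_0,\mathcal Q_1\in\mathcal P$ and that $\mathcal Q_j\in\mathcal P^+$ for $j\ge2$. Indeed, the derived fibre then lies in degrees $\le0$, so its $H^0$ is $\overline\Omega$.

The complex $\mathcal K$ is a Koszul complex with terms $\bigwedge^i\underline{\mathfrak b}$, where $\underline{\mathfrak b}$ is the universal Borel subalgebra. The bundle $\underline{\mathfrak b}$ is the direct sum of the scalars and of $\mathcal F_1\otimes V^\vee+V\otimes\mathcal F_2^\perp$. The latter is the cokernel of an injection $\mathcal O(-1,-1)\to\mathcal O(-1,0)^3\oplus\mathcal O(0,-1)^3$. So $\underline{\mathfrak b}[1]\in\mathcal P$, and $\mathcal K\in\mathcal P$.

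By Lemma 3.2, $\mathcal Q_0=\mathcal O$ and $\mathcal Q_1=[\mathfrak b_\tau^\vee\otimes\mathcal O\to\mathcal V^\vee]$, where $\mathcal V^\vee=\mathcal O(1,0)\oplus\mathcal O(0,1)\oplus\mathcal O$. The Koszul complex on $\mathbb P^2$ shows that $\mathcal V^\vee\in\mathcal P$. Hence $\mathcal Q_1\in\mathcal P$.

The kernel of $\theta:\bigoplus_i\bigwedge^iV\to\mathfrak b_\tau$ is a line. A direct calculation shows that it is spanned by $u_\tau=(e_{\tau,1},e_{\tau,2},0)$. It follows that $\mathcal H^0(\mathcal Q_1)$ is the structure sheaf $k$ of the reduced point $H_\tau\in\mathcal B$. This point is cut out by two sections of $\mathcal O(1,0)$ and one of $\mathcal O(0,1)$, so $k\in\mathcal P$.

Let $\bigoplus_{j\ge0}\mathcal Q'_j$ be the derived fibre of $\mathcal O_{X_{w_0}}$ over $(H_\tau,0)$. Then $\mathcal Q_0'=\mathcal O$, and there is a triangle $\mathcal Q_1'\to\mathcal Q_1\to k$. With the second flag fixed, $X_{w_0}$ is Cohen–Macaulay of codimension $3$ in $\mathcal B\times\mathfrak b_\tau$. Duality therefore gives
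$$\mathcal Q_j\simeq R\mathcal Hom(\mathcal Q'_{3-j},\mathcal O(-1,-1))[3].$$
The shift in the grading can be read off over the open orbit, where $X_{w_0}$ is a subbundle of corank $3$.

Thus $\mathcal Q_j=0$ for $j>3$, and $\mathcal Q_3=\mathcal O(-1,-1)[3]$. The complex $\mathcal Q_2$ is an iterated extension of $k[1]$, $\mathcal V(-1,-1)[3]$ and $\mathfrak b_\tau\otimes\mathcal O(-1,-1)[2]$. All of these lie in $\mathcal P^+$. ∎

**Proposition 3.8.** *If $n=3$, then $\mu_v=1+\sum_{\mathcal F\in\mathcal B_v}(2^{r(\mathcal F)}-1)$.*

*Proof.* Let $J\subset\Sigma_v$ be non-empty, and let $\Omega_J$ be the part of degree one in each $\tau\in J$ and zero elsewhere. Its fibre at $(H_\tau)_\tau$ is $\bigoplus_{(i_\tau)}\Gamma(\sum_{\tau\in J}\eta_{i_\tau})$. By (3.1) it is generated by the dual of $(\bigoplus_i\bigwedge^iV)^{\otimes J}$. Dividing by the images of the $\mathfrak b_\tau^\vee$ shows that $\dim\overline\Omega_J\le1$. Equality holds exactly when the functional $\bigotimes_{\tau\in J}u_\tau$ factors through the fibre of $\Omega_J$ at $(\Phi_v,\underline\varphi_v,(H_\tau))$.

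If the $H_\tau$, $\tau\in J$, all equal one flag $\mathcal F\in\mathcal B_v$, the functional does factor, through evaluation at $\mathcal F$.

Conversely, suppose it factors. For $i=1,2$ its component $\bigotimes_\tau e_{\tau,i}$ is then a symmetric tensor, and it lies in $V_{v,i}^{\otimes J}$. So the $H_\tau$ coincide and belong to $\mathcal B_v$. By Lemma 3.7 it remains to count these subsets $J$. ∎

## 4. Quasi-trianguline deformations

Let $K=F_v$ and $d=[K:\mathbb Q_p]$, and let $q$ be the cardinality of the residue field. Let $\rho_v$ be crystalline with regular Hodge–Tate weights $\mathbf h=(h_{\tau,1}<\dots<h_{\tau,n})_\tau$. Let $\mathcal E$ be the set of eigenvalues of $\Phi_v$. In this section we assume that no ratio of two elements of $\mathcal E$ is $q$. This holds at classical points (Lemma 5.1).

Let $\mathcal R$ be the Robba ring of $K$ with coefficients in $L$. Let $\mathcal C$ be the abelian category of $(\varphi,\Gamma)$-modules over $\mathcal R[1/t]$ that are successive extensions of the objects $S_a=\mathcal R(\mathrm{unr}(a))[1/t]$, $a\in\mathcal E$. For $\tau\in\Sigma_v$, the functor $D_\tau=D_{\rm pdR}(W_{\rm dR}(-))_\tau$ of [BHS3, §§3.1, 3.3] is exact on $\mathcal C$ and preserves ranks. It carries a nilpotent endomorphism $\nu_\tau$, and an object is de Rham exactly when all the $\nu_\tau$ vanish on it.

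Let $\mathcal C'$ be the category of finite dimensional modules over the free algebra $L\langle\phi,(\nu_\tau)_\tau\rangle$ whose simple subquotients are characters $\phi\mapsto a$, $\nu_\tau\mapsto0$, with $a\in\mathcal E$.

**Proposition 4.1.** *There is an equivalence $\mathbb D:\mathcal C\to\mathcal C'$ with natural isomorphisms $(\mathbb D,\nu_\tau)\simeq(D_\tau,\nu_\tau)$. On crystalline objects, $\phi$ is the linearized Frobenius and these isomorphisms are the identifications fixed in the introduction.*

*Proof.* A de Rham object of $\mathcal C$ is potentially semistable [Ber]. Its Weil–Deligne representation is unramified, and its monodromy vanishes by our assumption on $\mathcal E$. So it is crystalline. Let $\mathcal C^0$ be the subcategory of these objects.

The category $\mathcal C$ has finite length, and $\operatorname{End}(S_a)=L$. Each $D_\tau$ is pro-represented by the sum of the projective covers of the $S_a$. So the functors $D_\tau$ are isomorphic to one another. Fix $\tau_0$. Then $\mathcal C$ is the category of finite dimensional continuous modules over the pseudocompact algebra $\mathfrak A=\operatorname{End}(D_{\tau_0})$, and $\mathcal C^0$ corresponds to $\mathfrak A/\mathfrak i$ for a closed ideal $\mathfrak i$ contained in the radical.

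Elements and units of $\mathfrak A/\mathfrak i$ lift to elements and units of $\mathfrak A$. Hence the linearized Frobenius, and the given isomorphisms $D_\tau\simeq D_{\tau_0}$, extend from $\mathcal C^0$ to $\mathcal C$. This defines an exact functor $\mathbb D$, which is bijective on simple objects.

The cohomology of $\mathcal R(\delta)[1/t]$ is the colimit of that of the $t^{-k}\mathcal R(\delta)$. By [KPX, Proposition 6.2.8], $\operatorname{Ext}^1(S_a,S_b)$ has dimension $d$ if $a\ne b$ and $d+1$ if $a=b$, and the corresponding $H^2$ vanishes. So $\operatorname{Ext}^1_{\mathcal C}$ is right exact in each variable.

The groups $\operatorname{Ext}^1$ between simple objects of $\mathcal C'$ have the same dimensions. An extension of $S_a$ by $S_b$ that $\mathbb D$ splits is crystalline with semisimple Frobenius, hence split. So $\mathbb D$ is bijective on $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between simple objects. By the five lemma the same holds for all objects. Essential surjectivity follows by induction on the length. ∎

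Let $\mathcal T$ be the space of characters of $K^\times$, and let $X_{\rm tri}$ be the trianguline variety [BHS1].

**Proposition 4.2.** *There is an isomorphism*
$$R^\square_{\rho_v}\widehat\otimes\,\widehat{\mathcal O}_{\mathcal T^n,\mathrm{unr}(\underline\varphi_v)}\simeq\widehat{\mathcal O}_{\mathsf S_v,s_v}$$
*under which $\kappa_1$ is the weight of the character and de Rham deformations satisfy $\nu=0$. For $w\in\mathfrak S_n^{\Sigma_v}$, consider the completion of $X_{\rm tri}$ at $(\rho_v,z^{w(\mathbf h)}\mathrm{unr}(\underline\varphi_v))$, translated by $z^{-w(\mathbf h)}$. It lies in the schematic image of $\mathsf Y_v$, and $\kappa_1=w\kappa_2$ on it.*

*Proof.* By [BHS3, Proposition 3.5.1 and Theorem 3.2.5], deforming $\rho_v$ amounts to deforming $D_{\rm rig}(\rho_v)[1/t]$ together with a $\nu_\tau$-stable flag in each $D_\tau$. Deformations over an Artinian ring are flat module objects in $\mathcal C$. By Proposition 4.1 they correspond to deformations of $(V,\Phi_v,(H_\tau,0)_\tau)$.

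Thus $\operatorname{Spf}R^\square_{\rho_v}$ and the completion of $\mathfrak g\times\widetilde{\mathfrak g}^{\Sigma_v}$ are versal for the same groupoid, both of relative dimension $n^2$. They are therefore isomorphic over it.

In rank one, $\delta\mapsto\mathbb D(\mathcal R(\delta)[1/t])$ identifies the completion of $\mathcal T$ at $\mathrm{unr}(a)$ with that of $\mathbb A^{1+d}$ at $(a,0)$. Indeed, $\nu_\tau$ is the $\tau$-weight [BHS3, Lemma 3.3.6], and on unramified characters $\phi$ is the value at a uniformizer. This gives the isomorphism.

By [KPX, Corollary 6.3.10] there is a proper birational map $X'\to X_{\rm tri}$ over which, after inverting $t$, the universal $(\varphi,\Gamma)$-module has a triangulation with the universal parameter. Let $x'$ lie over our point $x$. Applying $\mathbb D$ over an Artinian quotient of $\mathcal O_{X',x'}$ gives a flag $\mathcal F$, hence a point of $\mathsf Y_v$. The map $\widehat{\mathcal O}_{X_{\rm tri},x}\to\prod_{x'}\widehat{\mathcal O}_{X',x'}$ is injective by the theorem on formal functions. This proves the inclusion.

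Finally, the Sen weights are the $h_{\tau,j}+\kappa_{2,\tau,j}$ by [BHS3, Lemma 3.7.5]. On $X_{\rm tri}$ they are also the weights of the parameter. Since $\mathbf h$ is regular, this gives $\kappa_1=w\kappa_2$. ∎

## 5. Global construction

We work under the assumptions of Theorem 1.2, and write $\delta=\delta_\lambda\varepsilon$ with $\delta_\lambda$ algebraic and $\varepsilon$ unramified. Until the end of §6.3 we also assume that $K^p$ is sufficiently small and that $K_v$ is a principal congruence subgroup for $v\in S\smallsetminus S_p$. Let $\mathbb H$ be the tensor product of the Hecke algebras of $(U(F_v),K_v)$ over these places, with coefficients in $L$.

### 5.1. Classical forms

**Lemma 5.1.** *For $v|p$, no ratio of two eigenvalues of $\Phi_v$ is $q_v$. For $v\in S\smallsetminus S_p$, the framed deformation space is smooth at $\rho_v$. The map $\mathbb H\to\operatorname{End}_L(S^{\rm cl}_\kappa(K^p)[\chi])$ is onto.*

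*Proof.* Let $\sigma$ be an automorphic representation that contributes. Its base change to $\mathrm{GL}_{n,E}$ is cuspidal, since $\rho$ is irreducible, so its local components are generic. Local-global compatibility [Ca] gives the first assertion, and shows that $H^0(F_v,\operatorname{ad}\rho_v(1))=0$ for $v\in S\smallsetminus S_p$. This gives the second.

Since $\sigma$ is unramified at the inert places, it is determined by $\rho$ and has multiplicity one [La, Théorèmes 5.4 and 5.9]. The representation $\sigma_p$ is an irreducible unramified principal series. By second adjointness, the $\varepsilon$-eigenspace of its Jacquet module is a line. Hence the classical eigenspace is $\bigotimes_{v\in S\smallsetminus S_p}\sigma_v^{K_v}$, an absolutely simple $\mathbb H$-module. ∎

### 5.2. The patching functor

Let $S_\infty\to R_\infty$ and $\Pi_\infty$ be the patched objects of [CEGGPS] and [BHS1, Théorème 3.5]. Let $M_\infty$ be the dual of the unit ball of $\Pi_\infty$. We perform the patching with an ultrafilter, as in [Sch, §9]. Then the integral Hecke operators in $\mathbb H$, which act at each finite level, act on $\Pi_\infty$ and commute with $R_\infty[G]$.

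Let $x$ be the point of $(\operatorname{Spf}R_\infty)^{\rm rig}$ given by $\rho$. Let $R$ be the completed local ring of $(\operatorname{Spf}R_\infty)^{\rm rig}\times\widehat T$ at $(x,\varepsilon)$. We identify characters of $T$ with parameters by the usual twist [BHS1, §3]. Lemma 5.1 and Proposition 4.2 then give
$$R\simeq\widehat{\mathcal O}_{\mathsf S,s}[[x_1,\dots,x_e]].$$

Let $\mathcal Y,\mathcal Y^\circ,\mathcal Y_w,\mathcal Z_w,\mathcal Z$ be the base changes to $R$ of the schemes of §3.3. The morphism $\mathcal Y\to\mathsf Y$ is regular, so the local statements of §3 remain valid. The schemes $\mathcal Y_w$ may be disconnected. But $\mathcal Y_{w_0}$ and $\mathcal Z$ have the connected closed fibre $\prod_v\mathcal B_v$, so they are integral.

Let $\Lambda$ be the completed local ring of $(\operatorname{Spf}S_\infty)^{\rm rig}\times\mathfrak t^\Sigma$ at the origin. Its dimension is that of the patched eigenvariety. This equals $\dim\mathcal Y$, because $\mathsf Y_v$ and $X_{\rm tri}$ both have dimension $n^2+[F_v:\mathbb Q_p]\frac{n(n+1)}2$.

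Let $\mathcal M(M)$ be the completed stalk at $(x,\varepsilon)$ of the coherent sheaf dual to $J_B(\operatorname{Hom}_{\mathfrak g^\Sigma}(M,\Pi_\infty^{\rm la}))$. For deformed objects we put $\mathcal M(M)=\varprojlim\mathcal M(M/\mathfrak m_A^k)$.

**Proposition 5.2.** *The functor $\mathcal M$ is exact and $A$-linear, and $\mathbb H$ acts on it. Moreover:*

1. *$\mathcal M(M)$ is finite free over $\Lambda$ for $M\in\widetilde{\mathcal O}$, and over $\Lambda/\mathfrak m_A$ for $M\in\mathcal O$.*
2. *The closed fibres of $\mathcal M(\widetilde M(\lambda))$ and $\mathcal M(L(\lambda))$ over $R$ are dual to $S^\dagger_\kappa(K^p)[\chi]$ and $S^{\rm cl}_\kappa(K^p)[\chi]$.*
3. *$\mathcal M(\widetilde M_w)$ is a module over the reduced scheme $\pi(\mathcal Y_w)$.*
4. *$\mathcal M(L(\lambda))$ is supported on $\pi(\mathcal Z)$.*

*Proof.* Exactness and (1) are proved in [HHS, §§3 and 6.1], where no genericity is assumed. Assertion (2) follows from the definition of $\mathcal M$.

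By [HHS, §3.4], $\mathcal M(\widetilde M_w)$ is the completed stalk at $(x,\delta_{ww_0\cdot\lambda}\varepsilon)$ of the sheaf defining the patched eigenvariety. The eigenvariety is reduced and maps to the trianguline varieties [BHS1, Corollaire 3.20 and Théorème 3.21]. By Proposition 4.2 and (1), the support of $\mathcal M(\widetilde M_w)$ is a reduced union of images of components of $\mathcal Y$ on which $\kappa_1=w\kappa_2$. By (X1), these components lie in $\mathcal Y_w$. This proves (3).

Since $\varepsilon$ is unramified, $\mathcal M(L(\lambda))$ only involves locally algebraic vectors of Iwahori level. On these, $R_\infty$ acts through the semistable deformation rings [CEGGPS, Lemma 4.17]. So $\nu=0$ on the support, which gives (4). ∎

### 5.3. A pairing

Let $\mathfrak d\in A$ be the product of the positive roots, and put $\mathcal M_\lambda=\mathcal M(\widetilde M(\lambda))$.

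**Proposition 5.3.** *There is an $R$-linear map $\beta:\mathcal M_\lambda\to\operatorname{Hom}_\Lambda(\mathcal M_\lambda,\Lambda)$ whose cokernel is killed by a power of $\mathfrak d$.*

*Proof.* *Step 1: an anti-involution.* Let $Q$ be one of the sets of Taylor–Wiles places. Recall from [Th] and [CEGGPS, §2] that the level at $v\in Q$ is the subgroup of a standard two-block parahoric defined by a condition on the determinant of one block. The quotients form the abelian group $\Delta_Q$ of diamond operators. The summand that is patched is cut out by an idempotent in a commutative algebra generated by Hecke operators of diagonal matrices at split places.

At each split place put $g^*=z_v^{-1}\,{}^tg\,z_v$, where

- $z_v=\operatorname{diag}(\varpi_v^{n-1},\dots,\varpi_v,1)$ for $v|p$;
- $z_v=\operatorname{diag}(\varpi_v,\dots,\varpi_v,1,\dots,1)$, according to the two blocks, for $v\in Q$;
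- $z_v=1$ otherwise.

This anti-involution fixes diagonal matrices and preserves the tame level. Let $T_1$ be the maximal pro-$p$ subgroup of $T$. The intersection of the pro-$p$ Iwahori subgroup of $G$ with its image under $*$ is the $*$-stable group $I=N_0^*T_1N_0$.

Complex conjugation in an orthogonal basis defines an automorphism $c$ of $U$. At a split place it differs from $g\mapsto(g^*)^{-1}$ by an inner automorphism. At an inert place it preserves the conjugacy class of $K_v$. Let $\mathrm{Sh}$ be the quotient of $U(F)\backslash U(\mathbb A_F^\infty)$ by the tame level attached to $Q$. For a suitable $\gamma\in U(\mathbb A_F^\infty)$, the map $\iota(y)=c(y)\gamma$ is then a homeomorphism of $\mathrm{Sh}$, and $\iota(yg)=\iota(y)(g^*)^{-1}$ for $g$ supported at split places.

*Step 2: kernels.* For a continuous function $f:G\to\mathcal O_L$ with compact support, put
$$K_f(y,y')=\sum_{(g,a)\in G\times\Delta_Q,\ \iota(y)ga=y'}f(g)\,[a].$$
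This is a finite sum. It defines an $\mathcal O_L[\Delta_Q]$-bilinear form on the measures on $\mathrm{Sh}$, with the following properties.

- (a) $K_f(ya,y'b)=K_{f(a^*\,\cdot\,b)}(y,y')$ for $a,b\in G$.
- (b) The Hecke operators of diagonal matrices at split places away from $p$ are self-adjoint.
- (c) There are bases $(y_i)$ and $(y_i')$ over $\mathcal O_L[\Delta_Q][[I]]$ with $K_f(y_ia,y_j'b)=\delta_{ij}f(a^*b)$, for $a,b\in I$ and $f$ supported in $I$.

For (c), take representatives $y_i$ of the orbits of $I\times\Delta_Q$, which acts freely, and put $y_i'=\iota(y_i)$. Property (c) says that a sesquilinear pairing with values in the local ring $\mathcal O_L[\Delta_Q][[I]]$ is perfect. By (b), it passes to the summand that is patched.

The Galois deformation ring acts through the Hecke algebra, so it is self-adjoint too. We extend $K_f$ linearly in the framing variables. Modulo an open ideal of $S_\infty$ it factors through a finite level at $p$ that is independent of $Q$, so it passes to the ultraproduct. We obtain $S_\infty$-valued forms $K_f$ on $M_\infty$. They satisfy (a), they satisfy (c) over $S_\infty[[I]]$, and $R_\infty$ is self-adjoint for them.

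*Step 3: the finite slope part.* Let $B$ be an Artinian quotient of $\Lambda$, and let $\kappa_B:T_1\to B^\times$ be the corresponding deformation of $\delta_\lambda$. Let $\mathcal A_B$ be the space of continuous $S_\infty$-linear maps $M_\infty\to B$ that are locally analytic, $N_0$-invariant and of weight $\kappa_B$. Either basis in (c) identifies $\mathcal A_B$ with a finite sum of copies of $C^{\rm la}(N_0^*,B)$.

Let $\psi$ be the function supported on $I$ with $\psi(n^*t_1n')=\kappa_B(t_1)$. For $t\in T^+$, the function
$$g\mapsto\sum_{n\in N_0/tN_0t^{-1}}\psi(gnt)$$
is supported on $N_0^*T_1t^{-1}N_0$ and takes the value $\kappa_B(t_1)$ at $n^*t_1t^{-1}n'$. It is invariant under $*$. By (a), $[t]$ is therefore self-adjoint for $K_\psi$. By (c), $K_\psi$ is locally analytic. So contraction with $K_\psi$ defines an $R_\infty[T^+]$-equivariant map $\beta_B:\mathcal A_B^\vee\to\mathcal A_B$, where $\vee$ denotes the continuous $B$-dual.

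For strictly dominant $t$, the operator $[t]$ is compact on the Banach spaces of which $\mathcal A_B$ is the inductive limit [Em, §4.2]. By Riesz theory, $\mathcal A_B$ is the topological direct sum of a finite dimensional space on which $[t]-\delta(t)$ is nilpotent and a space on which it is invertible. Any equivariant map respects such decompositions.

Localizing the first summand at $(x,\delta)$ gives a continuous projector $e$ with $e\beta_B=\beta_Be^\vee$. By the definition of $\mathcal M$, we have $e\mathcal A_B=\operatorname{Hom}_\Lambda(\mathcal M_\lambda,B)$. Since $\mathcal M_\lambda$ is free over $\Lambda$, the limit over $B$ of the maps $e\beta_B$ is an $R$-linear map $\beta:\mathcal M_\lambda\to\operatorname{Hom}_\Lambda(\mathcal M_\lambda,\Lambda)$.

*Step 4: the cokernel.* Polynomials are dense in $C^{\rm la}(N_0^*,L)$. By Nakayama's lemma, $\operatorname{Hom}_\Lambda(\mathcal M_\lambda,\Lambda)$ is generated by finitely many elements $eP_j$, where each $P_j$ is a tuple of polynomials.

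For $a,b\in N_0^*$, the value $\psi(a^*b)$ is a product of characters evaluated at the principal minors of $a^*b$. These minors are polynomials, equal to $1$ for $a=1$. So the derivatives of $\psi(a^*b)$ in $a$, taken at $a=1$, are polynomials in $b$. The resulting map from $U(\operatorname{Lie}N_0^*)\otimes A$ to polynomials is the Shapovalov map $\widetilde M(\lambda)\to\widetilde M(\lambda)^\vee$, up to rescaling the weight spaces.

By (O3), there is a $k$ such that each $\mathfrak d^kP_j$ is the image under $\beta_B$ of a distribution that does not depend on $B$. Hence $\mathfrak d^keP_j$ lies in the image of $\beta$. ∎

## 6. Main results

By Lemma 3.4, any module over $\pi(\mathcal Y)$ defines a coherent sheaf on $\mathcal Y^\circ$. This open set contains the generic points of all the $\mathcal Y_w$ and $\mathcal Z_w$.

### 6.1. Reduction to rank one

**Lemma 6.1.** *Let $\mathcal M'$ be a direct summand of the functor $\mathcal M$, and let $r$ be the rank of $\mathcal M'(\widetilde M_{w_0})$ on $\mathcal Y_{w_0}$. At the generic point of $\mathcal Z$, the stalk of $\mathcal M'(L(\lambda))$ is an $r$-dimensional vector space over the residue field. For every $w$, the module $\mathcal M'(\widetilde M_w)$ has rank $r$ on each component of $\mathcal Y_w$.*

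*Proof.* We adapt the counting argument in the proof of [BHS3, Theorem 5.3.3]. Each component of $\mathcal Y_w$ contains a closed point, and such a point lies in $\mathcal Z_w$. So the component contains a generic point $\zeta$ of $\mathcal Z_w$.

Let $a(w')$ be the length of $\mathcal M'(L_{w'})_\zeta$. It vanishes unless $w'\ge w$, by Proposition 5.2(3). Let $w'\ge w$ with $\ell(w')-\ell(w)\le2$. By (X2) and the Cohen–Macaulay property, the length of $\mathcal M'(M_{w'})_\zeta$ is the rank of $\mathcal M'(\widetilde M_{w'})$ on the component of $\mathcal Y_{w'}$ through $\zeta$. By (O1), this rank is
$$\sum_{w\le w''\le w'}a(w'').$$
For $w=w_0$ this gives the first assertion, since $\mathcal Y_{w_0}\cap\kappa_1^{-1}(0)$ is reduced at $\zeta$.

We prove that $a(w)=r$ by descending induction on $\ell(w)$. If $\ell(w)=\ell(w_0)-1$, then $a(w)+a(w_0)=r$, and $a(w_0)=0$ by Proposition 5.2(4).

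Otherwise choose $w_3>w$ of length $\ell(w)+2$, and let $w_1,w_2$ be the two elements strictly between them. The induction hypothesis gives
$$a(w)+a(w_1)=a(w)+a(w_2)=a(w)+a(w_1)+a(w_2)+a(w_3)=r .$$
Hence $a(w_2)=0$ and $a(w)=r$. ∎

**Lemma 6.2.** *There is a direct summand $\mathcal M_1$ of $\mathcal M$ with $r=1$ such that $\mathcal M_\lambda\simeq\mathcal M_1(\widetilde M(\lambda))^{\oplus m}$. The modules $\mathcal M_1(L(\lambda))$ and $\mathcal M(L(\lambda))$ are free over $\pi(\mathcal Z)$, of ranks $1$ and $m$.*

*Proof.* By Lemma 5.1, choose $h\in\mathbb H$ with $m$ distinct eigenvalues $c_1,\dots,c_m\in L$ on the classical eigenspace. Since $R$ is complete, the part $\mathcal M_i$ of $\mathcal M$ on which $h-c_i$ is topologically nilpotent is a direct summand. The complement of $\bigoplus_i\mathcal M_i$ vanishes on $L(\lambda)$, hence on $\widetilde M(\lambda)$ by Lemma 6.1.

Each $\mathcal M_i(L(\lambda))$ is non-zero and cyclic, so $r=1$ for $\mathcal M_i$. This module is Cohen–Macaulay and has length one at the generic point of its support $\pi(\mathcal Z)$. So it is isomorphic to $\mathcal O_{\pi(\mathcal Z)}$.

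Choose an element of $\mathbb H$ that exchanges the $i$-th and $j$-th eigenlines. It gives maps $\mathcal M_i\to\mathcal M_j\to\mathcal M_i$ whose composite is non-zero on the closed fibre of $\mathcal M_i(L(\lambda))$. The module $\mathcal M_i(\widetilde M(\lambda))$ is torsion free of rank one over a complete local domain, so its endomorphism ring is local. The composite is therefore an automorphism of this module. By symmetry, $\mathcal M_i(\widetilde M(\lambda))\simeq\mathcal M_j(\widetilde M(\lambda))$. ∎

### 6.2. The antidominant projective

Put $N=\mathcal M_1(P)$ and $N_w=\mathcal M_1(\widetilde M_w^\vee)$. These modules are Cohen–Macaulay and flat over $A$. By (O3) and Lemma 6.1, $N_w$ is a module over $\pi(\mathcal Y_w)$ of rank one on each component. By (O2), $N$ surjects onto each $N_w$ and embeds in $\bigoplus_wN_w$. In particular, $N$ is a module over $\pi(\mathcal Y)$.

**Proposition 6.3.** *The sheaf defined by $N$ on $\mathcal Y^\circ$ is invertible, and it extends to a line bundle $\mathcal N$ on $\mathcal Y$.*

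*Proof.* Let $\xi$ be a node on $\mathcal Y_w$ and $\mathcal Y_{w'}$, with $w'=s_\alpha w<w$. The module
$$Q_{w,w'}=\operatorname{coker}(N\to N_w\oplus N_{w'})$$
is a quotient of both $N_w$ and $N_{w'}$. With $u$ and $a$ as in Lemma 2.1, the map $(\mathcal M_1(u),-a)$ induces a map $Q_{w,w'}\to N_{w'}/\alpha$. The point $\xi$ lies over the prime $(\alpha)$ of $A$, so $a$ is a unit at $\xi$. Hence
$$(Q_{w,w'})_\xi\ne0.\tag{6.1}$$

Now localize at a point $y\in\mathcal Y^\circ$ where the flags have relative position $w_y$. The scheme $\mathcal Y_{w_y}$ is regular at $y$, so $N_{w_y}$ is free of rank one. Choose $\sigma\in N_y$ whose image generates it.

**Claim.** *The element $\sigma$ generates $N_w$ at $y$ for every $w$ with $y\in\mathcal Y_w$.*

We argue by induction on $\ell(w)$. Let $w>w_y$, so that $y\in\partial\mathcal Y_w$. The module $N_w$ is reflexive of rank one over a normal domain. If the claim fails, the support of $N_w/\mathcal O\sigma$ therefore has a component of codimension $\le1$. Since $\partial\mathcal Y_w$ is the zero set of one function, Krull's theorem gives a point $y'\in\partial\mathcal Y_w$ in this support, of codimension $\le2$ in $\mathcal Y_w$.

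The point $y'$ lies in the closure of a node shared with some $\mathcal Y_{w'}$, $w'<w$. By (6.1), $Q_{w,w'}$ is non-zero at $y'$. By induction it is generated there by the image of $\sigma$. So $\sigma$ is non-zero in the fibre of $N_w$ at $y'$. But $\mathcal Y_w$ is regular at $y'$ by Lemma 3.1, so this fibre has dimension one. Thus $\sigma$ generates $N_w$ at $y'$, a contradiction. This proves the claim.

At $y$ we now have
$$\mathcal O_{\mathcal Y}\,\sigma\subset N\subset\bigoplus_w\mathcal O_{\mathcal Y_w}\sigma .$$
The first inclusion is an equality at the points that lie on only one component. At a node, the outer inclusion has colength one and the second inclusion is strict by (6.1). So the first inclusion is an equality in codimension $\le1$. Both its terms are Cohen–Macaulay, so it is an equality, and $N$ is invertible on $\mathcal Y^\circ$.

By Lemma 3.4, each local ring of $\mathcal Y$ at a point outside $\mathcal Y^\circ$ is either regular of dimension $3$ or a complete intersection of dimension $\ge4$. Such rings are parafactorial [SGA2, XI, Théorème 3.13]. Hence every line bundle on $\mathcal Y^\circ$ extends to $\mathcal Y$. ∎

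**Corollary 6.4.** *There is a line bundle $\mathcal L$ on $\mathcal Y_{w_0}$, trivial on $\mathcal Z$, such that $\mathcal M_1(\widetilde M(\lambda))\simeq H^0(\mathcal Y_{w_0},\omega^\natural\otimes\mathcal L)$.*

*Proof.* By (O2), the quotient $N/\mathcal M_1(\widetilde M(\lambda))$ is flat over $A$, and it is generically $\bigoplus_{w\ne w_0}N_w$. So $\mathcal M_1(\widetilde M(\lambda))$ consists of the elements of $N$ that vanish on all the $\mathcal Y_w$ with $w\ne w_0$. On $\mathcal Y^\circ$ it is therefore
$$\mathcal Hom(\mathcal O_{\mathcal Y_{w_0}},\mathcal O_{\mathcal Y})\otimes\mathcal N=\omega^\natural\otimes\mathcal L,\qquad\mathcal L=\mathcal N\Big(-\sum_\tau D_\tau\Big)\Big|_{\mathcal Y_{w_0}} .$$
Here $D_\tau$ is the pullback of $D$ under $(\mathcal F,\mathcal H_\tau)$. Both sides of the asserted isomorphism are determined by their sections over $\mathcal Y^\circ$, by the Cohen–Macaulay property and Lemma 3.4.

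By Lemma 3.2, the quotient of $\omega^\natural|_{\mathcal Z}$ by its torsion is $\mathcal O_{\mathcal Z}$. The surjection onto $\mathcal M_1(L(\lambda))\simeq\mathcal O_{\pi(\mathcal Z)}$ thus trivializes $\mathcal L$ on $\mathcal Z\cap\mathcal Y^\circ$. The complement of this open set has codimension $\ge2$ in the regular scheme $\mathcal Z$. So $\mathcal L|_{\mathcal Z}$ is trivial. ∎

### 6.3. Duality

**Proposition 6.5.** *The line bundle $\mathcal L$ is trivial.*

*Proof.* Let $\mathcal Y'\subset\mathcal Y_{w_0}$ be the open set where $\mathfrak d$ is invertible. There every $\nu_\tau$ is regular semisimple and $\mathcal F$ is opposite to $\mathcal H_\tau$. So $\mathcal Y'\subset\mathcal Y^\circ$, and $\omega^\natural=\mathcal O$ on $\mathcal Y'$.

Let $c=\dim R-\dim\Lambda$. Local duality gives $\operatorname{Hom}_\Lambda(\mathcal M_\lambda,\Lambda)\simeq\operatorname{Ext}^c_R(\mathcal M_\lambda,R)$. On $\mathcal Y'$ this is $(\mathcal L^{-1})^{\oplus m}$ twisted by the determinant of the normal bundle. That determinant is trivial. Indeed, it is pulled back from the corresponding open subset of $\mathsf Y_{w_0}$, which is an open subset of an affine space once the $\mathcal H_\tau$ are restricted to open cells around the $H_\tau$.

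Proposition 5.3 now gives a surjection $\mathcal L^{\oplus m}\to(\mathcal L^{-1})^{\oplus m}$ on $\mathcal Y'$. Taking determinants, $\mathcal L^{\otimes2m}$ is trivial on $\mathcal Y'$. Since $\mathcal Y_{w_0}$ is normal, $\mathcal L^{\otimes 2m}\simeq\mathcal O(D')$ for a divisor $D'$ supported on $\{\mathfrak d=0\}$.

Let $\vartheta$ be the Euler derivation of $\mathcal O_{\mathcal Y_{w_0}}$ given by scaling all the $\nu_\tau$. It preserves the ideal $(\mathfrak d)$. In characteristic zero it therefore preserves the minimal primes of this ideal, and hence the fractional ideal $\mathcal O(D')$. For a local generator $f$ of $\mathcal L$ put
$$\nabla f=\frac1{2m}\,\frac{\vartheta(f^{\otimes2m})}{f^{\otimes2m}}\,f .$$
This defines a connection on $\mathcal L$ along $\vartheta$.

Let $\mathcal J$ be the ideal of $\mathcal Z$. On $\mathcal L/\mathcal J\mathcal L$ the operator $\nabla$ is multiplication by a function on $\mathcal Z$. Subtract from $\nabla$ the pullback of this function under the projection $\mathcal Y_{w_0}\to\mathcal Z$. Then $\nabla$ acts on $\mathcal J^k\mathcal L/\mathcal J^{k+1}\mathcal L$ as multiplication by $k$.

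A trivializing section of $\mathcal L|_{\mathcal Z}$ thus lifts uniquely to a horizontal section of each $\mathcal L/\mathcal J^k\mathcal L$. The ideal $\mathcal J$ is generated by an ideal of the complete ring $R$. By the theorem on formal functions, these lifts come from a section of $\mathcal L$. This section vanishes nowhere, because $\mathcal Z$ contains every closed point. ∎

### 6.4. Consequences

*Proof of Theorem 1.3.* For the levels considered in §5, combine Lemma 6.2, Corollary 6.4 and Proposition 6.5.

A general $K^p$ contains such a level, possibly after adding a split place to $S$. By the Chebotarev density theorem, enlarging $S$ does not change the eigenspaces. We take as patching functor of level $K^p$ the direct summand $e\mathcal M$, where $e\in\mathbb H$ is the idempotent of $K^p$.

By the Krull–Schmidt theorem, $e\mathcal M_\lambda\simeq(\pi_*\omega^\natural\otimes R)^{\oplus r}$ for some $r$. By Lemmas 6.1 and 6.2, $e\mathcal M(L(\lambda))$ is free of rank $r$ over $\pi(\mathcal Z)$. So $r=\dim S^{\rm cl}_\kappa(K^p)[\chi]$. ∎

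*Proof of Theorem 1.2.* Take closed fibres in Theorem 1.3, and use Proposition 5.2(2) and the Künneth formula $\pi_*\omega^\natural=\boxtimes_v\Omega_v$. This gives the formula for the dimension. Assertions (1), (2) and the case $n=2$ follow from Proposition 3.6. The case $n=3$ is Proposition 3.8. ∎

## 7. Existence of non-classical forms without complex multiplication

By Theorem 1.2, for $n\ge3$ a scalar Frobenius at one place forces non-classical eigenforms, whatever the Hodge flags are. Supersingular elliptic curves provide such Frobenius operators.

*Proof of Theorem 1.1.* Let $N_C$ be the conductor of $C$. By theorems of Elkies [El] and Serre [Se], there are infinitely many primes $p\ge2n+2$ of good supersingular reduction for which the representation on $C[p]$ has image $\mathrm{GL}_2(\mathbb F_p)$. Fix such a prime.

Choose a prime $\ell_1\equiv-1\pmod{8pN_C}$, and a prime $\ell_2\equiv3\pmod4$ such that $-\ell_2$ is not a square modulo $p$. Put
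$$F=\mathbb Q(\sqrt{\ell_1\ell_2}),\qquad E=\mathbb Q(\sqrt{-\ell_1},\sqrt{-\ell_2}).$$
Then $E/F$ is unramified at all finite places, the places above $pN_C$ split in $E/F$, and $p$ is inert in $F$. Also $\zeta_p\notin E$. If $n$ is even, then $4$ divides $n[F:\mathbb Q]$. So for every $n$ there is a totally definite unitary group $U$ in $n$ variables that is quasi-split at all finite places.

Let $\rho$ be the restriction to $\mathrm{Gal}_E$ of $\operatorname{Sym}^{n-1}H^1(C_{\overline{\mathbb Q}},\mathbb Q_p)$. Since $E(\zeta_p)/\mathbb Q$ is abelian, $\bar\rho(\mathrm{Gal}_{E(\zeta_p)})$ contains $\operatorname{Sym}^{n-1}\mathrm{SL}_2(\mathbb F_p)$. It is therefore absolutely irreducible. It is adequate because $p\ge2n+2$ [Th, Appendix].

By [NT] and solvable base change, $\rho$ comes from a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_{n,E}$, which is unramified at the inert places. This representation descends to $U$ [La, Théorème 5.4]. We obtain a level $K^p$ and a classical system $\chi$ that satisfy (TW).

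On $D_{\rm cris}(H^1(C_{\overline{\mathbb Q}},\mathbb Q_p))$ we have $\varphi^2=-p$. So $\Phi_v$ is scalar at the unique place $v|p$, and $\Sigma_v$ has two elements. Theorem 1.2 gives
$$\mu_v\ge1+2\Big(2^n-1-\frac{n(n+1)}2\Big)=2^{n+1}-n^2-n-1 .$$

The two Hodge flags are those attached to the Hodge line of $C$ and to its image under $\varphi$. They are distinct, because $\varphi$ has no eigenvalue in $\mathbb Q_p$. For $n=3$, Theorem 1.2(3) gives $\mu_v=1+1+1=3$. ∎

## References

- [Be] J. Bellaïche, *The Eigenbook*, Birkhäuser, 2021.
- [Ber] L. Berger, *Équations différentielles $p$-adiques et $(\varphi,N)$-modules filtrés*, Astérisque 319 (2008).
- [BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. ÉNS 45 (2012).
- [BD] C. Breuil, Y. Ding, *Hodge filtration and crystalline representations of $\mathrm{GL}_n$*, arXiv:2512.12153.
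- [BHS1] C. Breuil, E. Hellmann, B. Schraen, *Une interprétation modulaire de la variété trianguline*, Math. Ann. 367 (2017).
- [BHS2] C. Breuil, E. Hellmann, B. Schraen, *Smoothness and classicality on eigenvarieties*, Invent. Math. 209 (2017).
- [BHS3] C. Breuil, E. Hellmann, B. Schraen, *A local model for the trianguline variety and applications*, Publ. Math. IHÉS 130 (2019).
- [Br] B. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993).
- [Ca] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012); *Monodromy and local-global compatibility for $l=p$*, Algebra Number Theory 8 (2014).
- [CEGGPS] A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Paškūnas, S. W. Shin, *Patching and the $p$-adic local Langlands correspondence*, Camb. J. Math. 4 (2016).
- [El] N. Elkies, *The existence of infinitely many supersingular primes for every elliptic curve over $\mathbb Q$*, Invent. Math. 89 (1987).
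- [Em] M. Emerton, *Jacquet modules of locally analytic representations of $p$-adic reductive groups I*, Ann. Sci. ÉNS 39 (2006).
- [EGH] M. Emerton, T. Gee, E. Hellmann, *An introduction to the categorical $p$-adic Langlands program*, arXiv:2210.01404.
- [HHS] E. Hellmann, V. Hernandez, B. Schraen, *Patching and multiplicities of $p$-adic eigenforms*, arXiv:2406.01129.
- [Hu] J. Humphreys, *Representations of semisimple Lie algebras in the BGG category $\mathcal O$*, AMS, 2008.
- [KPX] K. Kedlaya, J. Pottharst, L. Xiao, *Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules*, J. Amer. Math. Soc. 27 (2014).
- [La] J.-P. Labesse, *Changement de base CM et séries discrètes*, in *On the stabilization of the trace formula*, International Press, 2011.
- [Ma] J. Manning, *Patching and multiplicity $2^k$ for Shimura curves*, Algebra Number Theory 15 (2021).
- [NT] J. Newton, J. Thorne, *Symmetric power functoriality for holomorphic modular forms, II*, Publ. Math. IHÉS 134 (2021).
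- [Sch] P. Scholze, *On the $p$-adic cohomology of the Lubin–Tate tower*, Ann. Sci. ÉNS 51 (2018).
- [Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).
- [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.
- [So] W. Soergel, *Kategorie $\mathcal O$, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990).
- [SW] M. Strauch, Z. Wu, *Bernstein–Zelevinsky duality for locally analytic principal series representations*, preprint, 2025.
- [Th] J. Thorne, *On the automorphy of $l$-adic Galois representations with small residual image*, with an appendix by R. Guralnick, F. Herzig, R. Taylor and J. Thorne, J. Inst. Math. Jussieu 11 (2012).
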